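\documentclass{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newcommand{\R}{\mathbf R}
\newcommand{\Hyp}{\mathbb H}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Lip}{Lip}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{ques*}{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Sublinear rigidity and flexibility]{Sublinear rigidity of Fuchsian buildings and flexibility of nonuniform hyperbolic lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine what becomes of two quasiisometric rigidity theorems under sublinear biLipschitz equivalence. The theorem of Bourdon, Pajot and Xie survives: every such equivalence between Fuchsian buildings with cocompact lattices is sublinearly close to an isomorphism. Schwartz's theorem fails completely: all nonuniform lattices of a given real hyperbolic space are sublinearly biLipschitz equivalent.
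\end{abstract}

\maketitle

A map $f$ between pointed metric spaces is a $O(u)$-sublinear biLipschitz equivalence (SBE) if for some $C$ and all $x,x',y$,
\[
C^{-1}d(x,x')-Cu(|x|\vee|x'|)\leqslant d(fx,fx')\leqslant Cd(x,x')+Cu(|x|\vee|x'|)
\]
and $d(y,\operatorname{im}f)\leqslant Cu(|y|)$. Here $|\cdot|$ is the distance to the base point and $u$ is sublinear. The case $u=1$ is that of quasiisometries. Cornulier introduced these maps because they induce biLipschitz homeomorphisms of asymptotic cones \cite{Cor11,Cor19}. A basic problem is to decide which quasiisometric rigidity theorems remain true for them. Positive answers in higher rank were obtained by Grayevsky \cite{Gra}; see also \cite{GP}.

In negative curvature, a SBE has a boundary homeomorphism \cite{Cor19} which is quasisymmetric up to a sublinear error \cite{PalA}. Pallier showed that such homeomorphisms need not be absolutely continuous on lines \cite[Appendix]{PalB}, so that the classical proofs of rigidity do not apply. He turned to invariants, and proved that the conformal dimension of a Fuchsian building is preserved \cite{PalB}. This does not classify the buildings: for instance $I_{5,3}$ and $I_{9,5}$ have the same conformal dimension. The classification was left open in \cite{PalC}. Our first theorem settles it and identifies all the equivalences.

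\begin{thmA}
Let $\Delta,\Delta'$ be Fuchsian buildings admitting cocompact lattices. Every $O(u)$-SBE $\Delta\to\Delta'$ is $O(u)$-close to an isomorphism. Every finitely generated group SBE to $\Delta$ acts properly and cocompactly on $\Delta$.
\end{thmA}

For $u=1$ this is due to Bourdon and Pajot \cite{BP00} in the right-angled case and to Xie \cite{Xie} in general. We reduce to their theorem by showing that the boundary map is in fact quasisymmetric. In particular, the answer to Cornulier's question whether discrete hyperbolic groups can be SBE without being quasiisometric \cite[1.15]{Cor19} is no when one of the groups is a cocompact lattice of a Fuchsian building.

Schwartz \cite{Sch} proved that quasiisometric nonuniform lattices of $\Hyp^{n+1}$, $n\geqslant2$, are commensurable up to conjugation. Here the outcome is the opposite one.

\begin{thmB}
Let $n\geqslant2$ and $1-1/n<\theta<1$. Any two nonuniform lattices in $\operatorname{Isom}(\Hyp^{n+1})$ are $O(r^\theta)$-sublinearly biLipschitz equivalent.
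\end{thmB}

Thus the groups of all hyperbolic knots, which fall into infinitely many quasiisometry classes, lie in a single SBE class. The closest earlier result is that these lattices have biLipschitz asymptotic cones \cite{OS,Sis}. That is weaker: free groups and surface groups have isometric cones and are not SBE \cite{Cor19}.

Theorem A is proved by blowing up where a penalized distortion is nearly extremal, in the spirit of Zalcman's lemma. The limit is a function whose level sets have only large components, and differentiation rules this out. The use of Cheeger's theory on boundaries of buildings goes back, to our knowledge, to Kleiner (see \cite{Xie}). For Theorem B we match the cusps scale after scale by a quasiconformal map, keeping account of the distortion as in convex integration. We do not settle the question of \cite{PalB} on the classification of Heintze groups.

\subsubsection*{Conventions, notation}
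The function $u\geqslant1$ is nondecreasing, doubling and sublinear. Balls are closed unless stated otherwise. The letters $C$ and $c$ denote positive constants that may change from line to line. Fuchsian buildings are thick, as in \cite{Bou,PalB}. Section \ref{sec:lattices} is independent of the first two sections and has its own notation.

\section{Tempered homeomorphisms}

\subsection{Boundary maps}

\begin{definition}
A homeomorphism $\varphi$ between compact metric spaces is \emph{$\varepsilon$-tempered} if there is $C$ such that for $0<r\leqslant1$,
\[ d(x,a)\leqslant 2r,\quad d(x,b)\geqslant r\quad\Longrightarrow\quad d(\varphi x,\varphi a)\leqslant Cr^{-\varepsilon}d(\varphi x,\varphi b). \]
\end{definition}

The next lemma is a form of the sublinear Morse lemma of \cite{PalA}. We recall the argument.

\begin{lemma}\label{lem:morse}
Let $f:Y\to Y'$ be a $O(u)$-SBE of proper geodesic hyperbolic spaces. Its boundary map $\varphi$ is $\varepsilon$-tempered for all $\varepsilon>0$, for any visual metrics. If every point of $Y$ is within bounded distance of the three sides of an ideal triangle, then $\varphi$ determines $f$ up to $O(u)$.
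\end{lemma}

\begin{proof}
Let $\gamma$ be a geodesic line, or a ray from the base point $o$, and let $\gamma'$ be a geodesic joining the images of its endpoints. Let $m\in\gamma$ and $R=|m|\vee R_0$, with $R_0$ a large constant. We claim that $d(fm,\gamma')=O(u(R))$.

On $\gamma\cap B(m,R)$ the map $f$ is a quasigeodesic with additive constant $O(u(R))$. The bound in the Morse lemma is linear in that constant, so $fm$ is $O(u(R))$-close to the segment joining the images of the ends of $\gamma\cap B(m,R)$. Fix a small $a>0$. Two points on one side of $m$, at distances $t\geqslant R$ and $(1+a)t$ from $m$, have images with Gromov product at least $ct$ at $fm$. Hence, seen from $fm$, each end of the segment has Gromov product at least $cR$ with the corresponding end of $\gamma'$. The claim follows by hyperbolicity.

Now let $d(x,a)\leqslant2r$ and $d(x,b)\geqslant r$. The point $m\in[o,x)$ at distance $(x|b)_o$ from $o$ is within bounded distance of $[o,a)$ and of $(x,b)$. By the claim, $(\varphi x|\varphi a)\geqslant(\varphi x|\varphi b)-O(u(|m|))$. As $|m|=O(1+\log(1/r))$ and $u$ is sublinear, $\varphi$ is $\varepsilon$-tempered. For the last assertion, apply the claim to the three sides of a triangle.
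\end{proof}

\subsection{Fullness and layerings}

Let $Z,Z'$ be compact metric spaces of diameter $1$, with measures $\mu,\mu'$. We assume that for some $L\geqslant1$ the following hold in $Z$, and in $Z'$ with an exponent $Q'\leqslant Q$.
\begin{enumerate}[(Z1)]
\item $r^Q/L\leqslant\mu B(x,r)\leqslant Lr^Q$ for $0<r\leqslant1$.
\item Any two points $x,y$ lie in a continuum of diameter at most $Ld(x,y)$.
\item Any two points of $B(x,2r)\setminus B(x,r)$ lie in a continuum contained in $B(x,Lr)\setminus B(x,r/L)$.
\end{enumerate}
Put $N=8L$. The \emph{fullness} of a homeomorphism $\varphi:Z\to Z'$ at $(x,r)$ is
\[
\Theta(x,r)=\inf\Bigl\{t^{-Q'}\mu'\bigl(B(y,t)\cap\varphi B(x,Nr)\bigr):y\in\varphi B(x,r),\ 0<t\leqslant\diam\varphi B(x,r)\Bigr\}.
\]
If $\varphi$ is $(\varepsilon/Q')$-tempered, the intersection contains $B(y,cr^{\varepsilon/Q'}t)$. Therefore
\begin{equation}\label{eq:apriori}
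\Theta(x,r)\geqslant cr^\varepsilon .
\end{equation}

\begin{definition}
An \emph{$\varepsilon$-layering} of $B(x,r)\subset Z$ consists of a continuous function $F:Z\to[0,1/4]$ and a probability measure $\nu$ on $Z$ such that:
\begin{enumerate}[(a)]
\item $F$ takes all values of $[0,1/4]$ on some continuum in $B(x,3Lr)$;
\item $\osc(F,B(z,sr))^Q\leqslant2s^{-\varepsilon}\nu B(z,Nsr)$ for $z\in B(x,6Lr)$ and $s\leqslant1/4$;
\item each $z\in B(x,Nr)$ with $F(z)<1/4$ lies in a continuum which is not contained in $B(x,Nr)$ and on which $\osc F\leqslant\varepsilon$.
\end{enumerate}
\end{definition}

\begin{proposition}\label{prop:full}
If no ball of $Z$ has an $\varepsilon$-layering, then every $(\varepsilon/Q')$-tempered homeomorphism $\varphi:Z\to Z'$ satisfies $\inf\Theta>0$.
\end{proposition}

\begin{proof}
Fix $r_0\leqslant1$. By \eqref{eq:apriori}, $m=\inf\{(r_0/r)^\varepsilon\Theta(x,r):x\in Z,\ r\leqslant r_0\}$ is positive. Choose $r\leqslant r_0$ and $x,y,t$ as in the definition of $\Theta$ with
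\[ \kappa:=t^{-Q'}\mu'\bigl(B(y,t)\cap\varphi B(x,Nr)\bigr)\leqslant2m(r/r_0)^\varepsilon . \]
Then $\Theta(z,sr)\geqslant\kappa s^\varepsilon/2$ for all $z$ and all $s\leqslant1$. Set
\[
F(z)=\min\Bigl(\frac14,\frac{d(y,\varphi z)}t\Bigr),\qquad \nu(E)=\frac{\mu'\bigl(B(y,t)\cap\varphi(E\cap B(x,Nr))\bigr)}{\kappa t^{Q'}} .
\]
The set $\varphi B(x,r)$ contains $y$ and a point at distance at least $t/2$ from $y$, so (Z2) gives (a).

For (b), let $\omega=\osc(F,B(z,sr))>0$. The set $\varphi B(z,sr)$ has diameter at least $\omega t$ and contains a point $y_1\in B(y,t/4)$. Since $B(y_1,\omega t)\subset B(y,t)$ and $B(z,Nsr)\subset B(x,Nr)$,
\[ \kappa\,\nu B(z,Nsr)\geqslant\Theta(z,sr)\,\omega^{Q'}\geqslant\tfrac12\kappa s^\varepsilon\omega^Q . \]

For (c), let $\sigma=(2L\kappa)^{1/Q'}$ and suppose $\sigma\leqslant\min(1/2,\varepsilon/L)$. If $F(z)<1/4$, the ball $B(\varphi z,\sigma t)$ lies in $B(y,t)$ and has measure at least $2\kappa t^{Q'}$. It therefore contains a point outside $\varphi B(x,Nr)$. Join this point to $\varphi z$ using (Z2) and pull back the continuum. This gives (c).

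As there is no $\varepsilon$-layering, $\kappa$ is bounded below in terms of $\varepsilon,L,Q'$. So is $m\geqslant\kappa/2$. Finally $\Theta(\cdot,r_0)\geqslant m$, and $r_0$ was arbitrary.
\end{proof}

\subsection{From fullness to quasisymmetry}

\begin{proposition}\label{prop:qs}
If $\inf\Theta>0$, then $\varphi$ is quasisymmetric.
\end{proposition}

\begin{proof}
A weakly quasisymmetric homeomorphism of connected doubling spaces is quasisymmetric \cite[10.19]{Hei}. Applying this to $\varphi^{-1}$, it suffices to bound $d(x,a)/d(x,b)$ when $d(\varphi x,\varphi a)\leqslant t:=d(\varphi x,\varphi b)$. Constants may depend on $\varphi$. Choose $r_0$ such that balls of radius $2r_0$ have images of diameter less than $1/4$. For $d(x,b)\leqslant r\leqslant\min(r_0,d(x,a)/3)$, let $S=B(x,2r)\setminus B(x,r)$.

We claim that $\diam\varphi S>\tau:=t/(10L)$. Otherwise $\varphi S$ lies in a ball $B(w,\tau)$. The ball $B(w,L\tau)$ has diameter at most $t/5$. So it misses one of $\varphi x,\varphi b$, and it misses a point of $Z'\setminus\varphi B(x,2r)$, a set of diameter at least $1/4$. By (Z3) applied along a chain of annuli, these two points are joined by a continuum avoiding $B(w,\tau)$. This is impossible because $\varphi S$ separates them.

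By (Z2) applied to $\varphi x$ and $\varphi a$, there is $z_0\in S$ with $d(\varphi x,\varphi z_0)\leqslant Lt$. Choose $z_1\in S$ with $d(\varphi z_0,\varphi z_1)\geqslant\tau/2$ and join $z_0$ to $z_1$ using (Z3). Cover the resulting continuum by boundedly many balls of radius $r/(2LN)$ centred on it. On the continuum, $d(\varphi z_0,\varphi(\cdot))$ takes all values in $[0,\tau/2]$. Hence one of the balls has an image of diameter at least $ct$ which meets $B(\varphi z_0,\tau)$. By fullness,
\[ \mu'\Bigl(B(\varphi x,Ct)\cap\varphi\bigl(B(x,2Lr)\setminus B(x,r/3L)\bigr)\Bigr)\geqslant ct^{Q'} . \]
By (Z1), only boundedly many of these annuli can be disjoint. This bounds the ratio $d(x,a)/d(x,b)$.
\end{proof}

\section{Fuchsian buildings}

\subsection{Loewner spaces with a light function}

By a \emph{Loewner space} we mean a compact Ahlfors $Q$-regular space, $Q>1$, which supports a $Q$-Poincar\'e inequality. Such a space satisfies (Z2) and (Z3), and supports a $q$-Poincar\'e inequality for some $q<Q$, by the theorem of Keith and Zhong. The inequality passes to measured Gromov--Hausdorff limits of rescalings. See \cite[Chapters 8, 9, 11, 12]{HKST}.

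A Lipschitz map $\pi$ is \emph{Lipschitz light} if, for some $C$ and all $r$, every $r$-chain whose image has diameter at most $r$ has diameter at most $Cr$. Under (Z2) this means that $\diam E\leqslant C\diam\pi(E)$ for every continuum $E$. The property passes to limits of rescalings \cite[\S4]{Dav}.

Suppose that a complete doubling space with a Poincar\'e inequality has a Lipschitz light function $\pi$ to $\R$. By \cite{Che} it has differentiability charts, and by \cite[\S7]{Dav} they have dimension at most $1$. The pointwise Lipschitz constant $\Lip\pi$ is everywhere positive. So every Lipschitz function $F$ satisfies, at almost every $z$,
\begin{equation}\label{eq:diff}
F(z')-F(z)=a(z)\bigl(\pi(z')-\pi(z)\bigr)+o(d(z,z'))\qquad(z'\to z).
\end{equation}

\begin{theorem}\label{thm:improve}
Let $Z,Z'$ be Loewner spaces of dimensions $Q\geqslant Q'$, and assume that $Z$ has a Lipschitz light function $\pi:Z\to\R$. There is $\varepsilon>0$ such that every $\varepsilon$-tempered homeomorphism $Z\to Z'$ is quasisymmetric.
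\end{theorem}

\begin{proof}
By Propositions \ref{prop:full} and \ref{prop:qs}, we must show that there are no $\varepsilon$-layerings for small $\varepsilon$. Suppose that $(F_i,\nu_i)$ is an $\varepsilon_i$-layering of $B(x_i,r_i)$, with $\varepsilon_i\to0$. Rescale so that $r_i=1$.

\emph{Equicontinuity.} Let $z\in B(x_i,5L)$, let $s$ be small, and put $\omega=\osc(F_i,B(z,s))$. By (Z2), $F_i(B(z,3Ls))$ contains an interval of length $\omega$. By (c), each interior value of this interval is attained up to $\varepsilon_i$ on each sphere about $z$ of radius $\tau\in(3Ls,1/4)$. Cover such a sphere by boundedly many balls of radius $\tau/2N$ centred on it. On one of them $F_i$ oscillates by at least $c\omega-2\varepsilon_i$. By (b),
\[ \nu_i\{\tau/2\leqslant d(z,\cdot)\leqslant3\tau/2\}\geqslant cs^{\varepsilon_i}(c\omega-2\varepsilon_i)_+^Q . \]
There are $c\log(1/s)$ disjoint annuli of this kind. So $\omega\leqslant C(\log(1/s))^{-1/Q}$ for large $i$, uniformly in $z$.

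\emph{The limit.} Along a subsequence, the rescaled spaces converge to a $Q$-regular space $(Z_\infty,x_\infty,\mu)$ with a $q$-Poincar\'e inequality and a Lipschitz light function, still denoted $\pi$. On the open ball $U$ of centre $x_\infty$ and radius $5L$, the $F_i$ converge to a continuous function $F$ and the $\nu_i$ to a finite measure $\nu$. By (a), $F$ is not locally constant. By (b), $\osc(F,B(z,s))^Q\leqslant C\nu B(z,Cs)$ for small $s$. By (c), each point where $F<1/4$ lies in arbitrarily small nondegenerate continua on which $F$ is constant.

Let $B$ be a small open ball in $U$ and let
\[ E_\lambda=\{z\in B:\nu B(z,s)\leqslant\lambda^Qs^Q\text{ for all }s\}. \]
The maximal inequality gives $\mu(B\setminus E_\lambda)\leqslant C\lambda^{-Q}$. Moreover $|F(z')-F(z)|\leqslant C\lambda d(z,z')$ for $z\in E_\lambda$ and $z'\in B$. Extend $F|_{E_\lambda}$ to a $C\lambda$-Lipschitz function $F_\lambda$. Then $|F-F_\lambda|\leqslant C\lambda\,d(\cdot,E_\lambda)$ on $B$. At a density point of $E_\lambda$ where $F_\lambda$ satisfies \eqref{eq:diff}, the function $F$ therefore satisfies \eqref{eq:diff} with the same coefficient $a$.

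If $F<1/4$ at such a point, then $a=0$: on the small continua through it, $F$ is constant while $\pi$ oscillates proportionally to the diameter. On $E_\lambda\cap\{F=1/4\}$ the function $F_\lambda$ is constant. Thus $\Lip F_\lambda=0$ almost everywhere on $E_\lambda$, and
\[ \int_B(\Lip F_\lambda)^q\,d\mu\leqslant C\lambda^{q-Q}\longrightarrow0,\qquad\int_B|F-F_\lambda|\,d\mu\leqslant C\lambda^{1-Q}\longrightarrow0 . \]
By the Poincar\'e inequality $F$ is constant near the centre of $B$. So $F$ is locally constant, a contradiction.
\end{proof}

\subsection{The retraction is light}

Fix a chamber $c$ of a Fuchsian building $\Delta$. Let $|\cdot|_{\mathbf q}$ be Bourdon's weighted gallery distance, which is quasiisometric to the metric of $\Delta$, and let $\tau$ be the growth rate of an apartment for it. Bourdon's metric on $\partial_\infty\Delta$ is comparable to $e^{-\tau(\xi|\eta)}$, where the Gromov product is that of $|\cdot|_{\mathbf q}$ at $c$. It is Ahlfors regular of dimension $1+1/\tau$ \cite{Bou}, and it makes $\partial_\infty\Delta$ a Loewner space (\cite{BP99,BP02}; see \cite{Xie} for general Fuchsian buildings).

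\begin{lemma}\label{lem:light}
There is a Lipschitz light function $\partial_\infty\Delta\to\R$.
\end{lemma}

\begin{proof}
Let $A\simeq\Hyp^2$ be an apartment containing $c$, and let $\varrho:\Delta\to A$ be the retraction centred at $c$. It preserves the distance to $c$ and does not increase $|\cdot|_{\mathbf q}$, so it extends to a Lipschitz map of the boundaries. The circle $\partial_\infty A$ is $1$-regular and of bounded turning, hence biLipschitz to a round circle, which has a Lipschitz light function. It remains to prove the following: if a continuum $E\subset\partial_\infty\Delta$ is mapped by $\varrho$ into a short nondegenerate arc $I$, then $\diam E\leqslant C\diam I$.

Fix $o$ in the interior of $c$, and let $R$ be the distance in $A$ from $o$ to the geodesic joining the ends of $I$. Call a wall of $A$ \emph{long} if it has an endpoint in $I$ and meets $B(o,R-C_1)$. Two long walls are very close to each other along a long segment when $C_1$ is large. The system of walls is locally finite and cocompact, so for a suitable constant $C_1$ there is at most one long wall. Let $\xi$ be its endpoint in $I$, or any point of $I$ if there is no long wall.

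Choose a chamber $w$ whose interior meets $[o,\xi)$ at a distance between $R-C_1-1$ and $R-C_1$ from $o$. A wall separating $c$ from $w$ is crossed by this ray, so it is not long, and all of $I$ lies strictly beyond it. Let $\mathcal C$ be the intersection of the half-planes beyond these walls. Then $\mathcal C$ contains the part of $A$ near $I$, and each chamber of $\mathcal C$ is joined to $c$ by a minimal gallery through $w$.

For every chamber $d$ of $\Delta$ with $\varrho(d)\subset\mathcal C$, there is thus a unique chamber $g(d)\subset\varrho^{-1}(w)$ on a minimal gallery from $c$ to $d$. Consider a panel whose image is interior to $\mathcal C$. The function $g$ takes the same value on all chambers containing it, namely its value on the one closest to $c$. Chambers near a boundary point are joined by galleries that stay near that point. So $g$ extends to a locally constant function on $\varrho^{-1}(I)$, and it is constant on $E$. It follows that $\diam E\leqslant Ce^{-\tau|w-c|_{\mathbf q}}$. Finally, $w$ is within bounded distance of the centre of the triangle formed by $o$ and the ends of $I$, so $e^{-\tau|w-c|_{\mathbf q}}\leqslant C\diam I$.
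\end{proof}

\subsection{Proof of Theorem A}

Let $f:\Delta\to\Delta'$ be a $O(u)$-SBE with boundary map $\varphi$. By Lemma \ref{lem:morse}, $\varphi$ and $\varphi^{-1}$ are $\varepsilon$-tempered for all $\varepsilon$. By Lemma \ref{lem:light}, Theorem \ref{thm:improve} applies to at least one of them. So $\varphi$ is quasisymmetric, and is the boundary map of a quasiisometry \cite{BS}. Every quasiisometry between Fuchsian buildings with cocompact lattices is at finite distance from an isomorphism \cite{Xie}. By Lemma \ref{lem:morse}, $f$ is $O(u)$-close to this isomorphism.

Let $H$ be a finitely generated group with a SBE $f:H\to\Delta$. Then $H$ is hyperbolic \cite{Cor19}. Conjugating left translations by $f$ gives self-SBEs of $\Delta$. Hence the action of $H$ on $\partial_\infty\Delta\simeq\partial_\infty H$ is induced by automorphisms of $\Delta$, which are determined by their boundary maps. This action is proper and cocompact on distinct triples, so $H$ acts properly and cocompactly on $\Delta$. \qed

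\section{Nonuniform lattices}\label{sec:lattices}

\subsection{Horoballs}

Let $\Hyp=\R^n\times\R_{>0}$ and let $\Gamma$ be a nonuniform lattice. Choose an invariant family of disjoint open horoballs, one at each parabolic point. After conjugation, one of them is $\{y>1\}$. The others have base points $p\in P\subset\R^n$, called \emph{cusps}, and Euclidean diameters $r_p\leqslant1$. The complement $X$ of the horoballs, with its length metric, is quasiisometric to $\Gamma$.

Define the \emph{height} $h=\exp d(\cdot,X)$. For $y\geqslant1$ we have $h=y$. For $y\leqslant1$,
\[ h=\max\bigl(1,\sup\nolimits_ph_p\bigr),\qquad h_p(x,y)=\frac{r_py}{y^2+|x-p|^2} . \]
Disjointness and cocompactness give, for $p\ne q$ and $y\leqslant1$,
\begin{equation}\label{eq:horo}
|p-q|^2\geqslant r_pr_q,\qquad h_ph_q\leqslant1,\qquad\sup\nolimits_ph_p(x,y)\geqslant c .
\end{equation}

Let $d_h$ be the distance of the conformal metric $h\,ds$. The nearest point retraction $\pi:\Hyp\to X$ expands hyperbolic lengths by a factor at most $h$. So $d_h=d_X$ on $X$, and $d_h(a,\pi a)\leqslant h(a)$. The projection to a geodesic contracts by $1/\cosh d$ at distance $d$, and $\log h$ is $1$-Lipschitz. Hence
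\begin{equation}\label{eq:formula}
d_h(a,b)\leqslant\int_{[a,b]}h\,ds\leqslant2d_h(a,b),
\end{equation}
where $[a,b]$ is the hyperbolic geodesic. Primes refer to a second lattice $\Gamma'$.

\begin{proposition}\label{prop:main}
There is a quasiisometry $F$ of $\Hyp$ such that for all $T\geqslant1$ and every vertical segment $I\subset\{y\geqslant e^{-T}\}$,
\[ \int_I\max(h,h'\circ F)\,ds\leqslant C\int_I\min(h,h'\circ F)\,ds+CT^\theta . \]
\end{proposition}

\begin{proof}[Proof of Theorem B]
Let $a,b\in\{y\geqslant e^{-T}\}$. The geodesic $[a,b]$ fellow-travels the union of two vertical segments rising from $a$ and $b$, which we take of length at least $1$. By \eqref{eq:formula} and the Morse lemma, the integrals of $h$ and of $h'\circ F$ over this union are comparable to
\[ D=d_h(a,b)+h(a)\quad\text{and}\quad D'=d_{h'}(Fa,Fb)+h'(Fa) \]
respectively. So $D'\leqslant CD+CT^\theta$ and $D\leqslant CD'+CT^\theta$.

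For $a,b\in X$ we may take $T=1+|a|\vee|b|$. The case $a=b$ gives $h'(Fa)\leqslant CT^\theta$. Hence $f=\pi'\circ F:X\to X'$ satisfies the two inequalities of a $O(r^\theta)$-SBE. Any $b'\in X'$ is within bounded distance of a point $Fb$, for which we may take $T=C|b'|+C$. Then $h(b)\leqslant CT^\theta$, so $d_h(b,\pi b)\leqslant CT^\theta$ and $d_{X'}(f(\pi b),b')\leqslant CT^\theta$.
\end{proof}

The rest of the section proves Proposition \ref{prop:main}. We first need to find cusps near a given point.

\begin{lemma}\label{lem:partner}
For $z\in\R^n$ and $t\leqslant1$, there is $q\in P\cap B(z,10t)$ such that $r_q\geqslant ct/h(z,t)$ and $|q-q_1|\geqslant c\min(r_{q_1},t)$ for all $q_1\in P\setminus\{q\}$.
\end{lemma}

\begin{proof}
If some $q\in B(z,10t)$ has $r_q\geqslant t$, take it and use \eqref{eq:horo}. Otherwise let $H=h(z,t)$. All cusps in $B(z,2t)$ have diameter at most $Ct/H$. This is clear if $H=1$. If $H>1$, it follows from \eqref{eq:horo}, because the horoball containing $(z,t)$ is based outside $B(z,10t)$.

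Let $y=at/H$ with $a$ a small constant, and choose $q$ with $h_q(z,y)\geqslant c$. Then $r_q\geqslant cy$. If $|q-z|>t$, then $h_q(z,t)\geqslant ct/2y>H$, which is absurd. So $q\in B(z,t)$. A cusp $q_1\in B(q,t)$ has $r_{q_1}\leqslant Cr_q$, and \eqref{eq:horo} concludes.
\end{proof}

\subsection{Three moves}

Fix $\kappa>n-1$ with $\kappa/(\kappa+1)<\theta$, and then numbers
\[ 1+1/\kappa<\gamma<\gamma_1<n/(n-1),\qquad\gamma'=\gamma/(1+1/\kappa)>1 . \]
Fix $\beta>4$ so large that, with $\delta=2/(\beta-2)$,
\begin{equation}\label{eq:young}
\ell(\ell H)^\delta\leqslant\ell^{\gamma'}+H^{1/2}\qquad(\ell,H\geqslant1).
\end{equation}

For $A\in\mathrm{GL}_n^+(\R)$, put $\hat A=(\det A)^{-1/n}A$ and $\Phi(A)=\operatorname{tr}(\hat A\hat A^T)\geqslant n$. Let $S(A)$ be the traceless part of $\hat A\hat A^T$. For the Hilbert--Schmidt product,
\begin{equation}\label{eq:var}
\Phi((1+B)A)=\Phi(A)+2\langle S(A),B\rangle+O(|B|^2),
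\end{equation}
uniformly when $\Phi(A)$ is bounded. Also $|S(A)|\geqslant c$ when $\Phi(A)\geqslant n+1$.

A \emph{move} with centre $z$ and scale $t$ is a diffeomorphism of $\R^n$ supported in $B(z,t)$, of one of the following three kinds. We describe them for $z=0$ and $t=1$. They depend on a small parameter $\rho$.

A \emph{translation} takes one given point of $B(0,1/3)$ to another, and is a Euclidean translation near the first point. It has universal bounds on its distortion and on its first two derivatives.

A \emph{stretch} of exponent $\alpha\in\{\beta,1/\beta\}$ is
\[ \zeta\mapsto\zeta\exp\Bigl((1-\alpha)\int_{|\zeta|}^1\xi(s)\frac{ds}s\Bigr), \]
where $\xi$ is a standard cutoff supported in $[\rho,1]$ and equal to $1$ on $[2\rho,1/2]$. Its linear distortion is at most $\beta$. Near $0$ it is a homothety of ratio comparable to $\rho^{\alpha-1}$.

A \emph{relaxation} of strength $b>0$, in the direction of a traceless symmetric matrix $S$ with $|S|=1$, is $\zeta\mapsto\zeta+bw(\zeta)$, where
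\[ w(\zeta)=-\chi(|\zeta|)S\zeta,\qquad\chi(\tau)=(\rho^2+\tau^2)^{-\gamma_1/2}\chi_0(\tau). \]
Here $\chi_0$ is a fixed cutoff equal to $1$ on $[0,1/2]$ and to $0$ on $[1,\infty)$. Put $G=\rho^{-\gamma_1}$. Then $\chi\leqslant G$, and $\chi\geqslant G/2$ on $[0,\rho]$. Also $|Dw|+\rho|D^2w|\leqslant C(1+\chi)$. Since $S$ is traceless, $|Sv|^2\leqslant(n-1)/n$ for unit vectors $v$. So for $\tau=|\zeta|\leqslant1/2$,
\[ \langle S,Dw\rangle=-\chi-\tau\chi'(\tau)\,|S\zeta/\tau|^2\leqslant-\Bigl(1-\gamma_1\frac{n-1}n\Bigr)\chi\leqslant-c\chi . \]
Suppose that $bG$ is small, that $\Phi(A)$ is bounded, that $|S(A)|\geqslant c$, and that $S(A)/|S(A)|$ is close to $S$. By \eqref{eq:var}, at each point of the unit ball,
\begin{equation}\label{eq:relax}
\Phi((1+bDw)A)-\Phi(A)\leqslant Cb-cb\chi .
\end{equation}
So a relaxation lowers the distortion near its centre by much more than it raises it elsewhere.

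\subsection{The construction}

Choose $K\geqslant n+3$ such that composing a matrix with $\Phi\leqslant n+2$ with the derivative of a translation or a stretch gives $\Phi\leqslant K-1$. The remaining parameters are chosen in this order: $b_0,\eta$ small and $M$ large; then $\eta'$ small; then $\rho$ small; then $L_1$ large. In this subsection and in the displayed inequalities on gains and losses below, $C$ and $c$ do not depend on $\eta'$ or $\rho$. Put
\[ \Lambda=(\eta'\rho)^{-1},\qquad s_k=\Lambda^{-k},\qquad\epsilon_k=(k+1)^{-\theta(1+1/\kappa)} . \]
Note that $\sum\epsilon_k<\infty$, and that $G/\Lambda^\gamma\to\infty$ as $\rho\to0$.

We construct diffeomorphisms $\varphi_k$ of $\R^n$, starting from $\varphi_0=\mathrm{id}$. Write $A_k=D\varphi_k$. The \emph{target scale} and the \emph{margin} at level $k$ are the functions
\[ t_k=(\det A_k)^{1/n}s_k,\qquad\sigma_k=K+\sum_{i<k}\epsilon_i-\Phi(A_k). \]
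A source cusp $p\in P$ has \emph{position} $\varphi_k(p)$, \emph{scale} $t_k(p)$ and \emph{depth} $r_p/s_k$. A target cusp $q\in P'$ has position $q$, scale $t=t_k(\varphi_k^{-1}q)$ and depth $r'_q/t$. A cusp is \emph{active} if its depth is at least $M$. None is active at level $0$.

Some pairs $(p,q)\in P\times P'$ will be declared \emph{couples}, and from then on $\varphi_k(p)=q$. At least one member of a couple is active. The other cusps are \emph{single}. A \emph{site} is a couple or a single active cusp. We maintain two properties.
\begin{enumerate}[(I)]
\item $\sigma_k>0$ and $s_k|A_k^{-1}\nabla A_k|\leqslant\eta\sigma_k$.
\item At a couple of scale $t$ we have $\Phi(A_k)\leqslant n+3/2$, and there is no other site within $1000t$.
\end{enumerate}
By (I), the $\varphi_k$ are uniformly quasiconformal. Also, on a ball of radius any fixed multiple of $s_k$, the quantities $\hat A_k$, $t_k$, $\sigma_k$ have relative variation as small as we like, provided $\eta$ is small. By \eqref{eq:horo} and the choice of $M$, two active cusps from the same lattice are more than $1000$ times their scales apart.

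Call a single site \emph{calm} if $\Phi(A_k)\leqslant n+1$ there. Call two single sites \emph{neighbours} if their distance is at most three times the scale of the first. One is then a source cusp, which we regard as the first, and the other is a target cusp. We obtain $\varphi_{k+1}$ by composing $\varphi_k$ on the left with the following moves. Each is centred at a site, whose scale is denoted $t$.
\begin{enumerate}[(R1)]
\item If one of two neighbours is calm, make their positions equal by a translation of scale $10t$. They become a couple.
\item At a calm site without a neighbour, apply Lemma \ref{lem:partner} to the other lattice, at a small fixed multiple of the scale (in source coordinates if the other lattice is $\Gamma$). This gives a cusp positioned within $t/3$, which is single and inactive. Make the two positions equal by a translation of scale $t$. They become a couple.
\item At every other single site, apply a relaxation of scale $t$, in the direction of $S(A_k)$, with strength
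\[ b=b_0\min\{\sigma^{1+\kappa}\lambda^\gamma,\ \sigma,\ 1/G\}. \]
Here $\sigma$ and $\lambda$ are the margin and the depth of the site. Source cusps are treated before target cusps.
\item At a couple, apply a stretch of scale $t$. Its exponent is $\beta$ if the source depth exceeds $L_1$ times the target depth, and $1/\beta$ in the symmetric case. If neither holds, do nothing and call the couple \emph{settled}.
\end{enumerate}
The supports form a locally finite family. They are disjoint, except for two relaxations at neighbours. We have
\[ |\varphi_{k+1}-\varphi_k|\leqslant25t_k,\qquad t_{k+1}\leqslant t_k/M, \]
the second because $t_{k+1}/t_k\leqslant C\eta'\rho^{1/\beta}$. In particular depths increase geometrically and active cusps stay active. We take $L_1$ larger than any factor by which one stretch changes the ratio of the two depths. A settled couple stays settled.

\emph{Verification of} (I). If $\varphi_k(x)$ is in the support of a translation or a stretch, then $\sigma_{k+1}(x)\geqslant1$ by the choice of $K$. Otherwise \eqref{eq:relax} gives
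\begin{equation}\label{eq:margin}
\sigma_{k+1}(x)\geqslant\sigma_k(x)+\epsilon_k+\sum(cb\chi-Cb),
\end{equation}
summed over the relaxations, at most two, that affect $x$. As $b\leqslant b_0\sigma$, we get $\sigma_{k+1}\geqslant\sigma_k/2$ and $b(1+\chi)\leqslant C\sigma_{k+1}$. In all cases the new moves contribute at most $C\sigma_{k+1}/(\rho s_k)$ to $|A_{k+1}^{-1}\nabla A_{k+1}|$. Therefore
\[ s_{k+1}|A_{k+1}^{-1}\nabla A_{k+1}|\leqslant C(\eta'+\eta/\Lambda)\sigma_{k+1}\leqslant\eta\sigma_{k+1}. \]

\emph{Verification of} (II). At a couple, translations and stretches do not change $\Phi$. Every site contains an active cusp, so it suffices to show that a couple is far from any other active cusp $q_1$. If its member from the lattice of $q_1$ is active, this follows from \eqref{eq:horo}. If not, that member was chosen by Lemma \ref{lem:partner} at an earlier level. Its distance to $q_1$ is then at least $cM$ times the current scale.

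\medskip
The $\varphi_k$ converge to a quasiconformal homeomorphism $\varphi$ with $|\varphi-\varphi_k|\leqslant50t_k$. By (I) and quasisymmetry, $\diam\varphi B(x,s_k)$ is comparable to $t_k(x)$. Let
\[ F(x,y)=(\varphi(x),\diam\varphi B(x,y)) \]
be the usual extension of $\varphi$ to a quasiisometry of $\Hyp$. On $\{y\geqslant1\}$ both $h$ and $h'\circ F$ are comparable to $y$.

\subsection{The budget}

Fix $x\in\R^n$. From now on $\sigma_k$ and $t_k$ are evaluated at $x$, and all bounds are uniform in $x$. Say that a cusp is \emph{near} at level $k$ if its position is within $100t_k$ of $\varphi_k(x)$. A cusp near at one level is near at all earlier levels. At each level, at most one active cusp from each lattice is near.

Suppose that a cusp is relaxed at level $k$ and is near at level $k+1$. Then $x$ was within $C/\Lambda\leqslant\rho$ of the centre of that relaxation, in units of its scale. For a target cusp this uses the fact that it is treated last. So the corresponding term of \eqref{eq:margin} has
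\begin{equation}\label{eq:inner}
\chi\geqslant G/2 .
\end{equation}
Moreover the depth of that cusp is multiplied by at most $2\Lambda$.

Let $\lambda_k$ be the largest depth of a single active cusp near at level $k$, or $0$ if there is none. Put
\[ V_k=\sigma_k^{-\kappa},\qquad W_k=\min(\lambda_k^\gamma,V_k). \]
In the next two statements, constants may depend on all the parameters.

\begin{lemma}\label{lem:budget}
\begin{enumerate}[(i)]
\item For $k_1\leqslant k_2$, we have $\sum_{k=k_1}^{k_2}W_k\leqslant C(k_2-k_1)+C(k_2+1)^\theta$.
\item If a single active cusp of depth $\ell$ is near at level $k$, then $\ell^{\gamma'}\leqslant C(1+W_j)$ for some level $j\leqslant k$ at which it is active.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $U_k=V_k+W_k/10$. If a translation or a stretch affects $x$ at level $k$, then $V_{k+1}\leqslant1$. Suppose not. The losses in \eqref{eq:margin} total at most $Cb_0\sigma_kW_k/V_k$. As $b_0$ is small, they alone would raise $V_k$ to at most $U_k$. Write $g$ for the sum of the gains $cb\chi$. Since $\kappa\geqslant1$,
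\begin{equation}\label{eq:step}
V_{k+1}\bigl(1+(g+\epsilon_k)/\sigma_k\bigr)\leqslant U_k .
\end{equation}
A cusp that has just become active has depth at most a constant $C_0$. If $\lambda_{k+1}>C_0$, the cusp realizing $\lambda_{k+1}$ was active at level $k$ and stayed single, so it was relaxed. By \eqref{eq:inner},
\[ g\geqslant cb_0\min\bigl\{G\sigma_k^{1+\kappa}(\lambda_{k+1}/2\Lambda)^\gamma,\ G\sigma_k,\ 1\bigr\}. \]
As $G/\Lambda^\gamma$ is large, either $g\geqslant cb_0$, in which case $V_{k+1}\leqslant C$, or
\[ g/\sigma_k\geqslant4\min(\lambda_{k+1}^\gamma/V_k,1). \]

Combining this with \eqref{eq:step}, we see that one of the following holds at each level:
\begin{itemize}
\item $V_{k+1}\leqslant C$;
\item $V_{k+1}\leqslant V_k/4$, and then $V_{k+1}+W_{k+1}\leqslant U_k$;
\item $V_{k+1}+W_{k+1}+c\,\epsilon_kV_{k+1}^{1+1/\kappa}\leqslant U_k+C$.
\end{itemize}
By the choice of $\epsilon_k$, in all three cases $U_{k+1}\leqslant\max(U_k,C(k+1)^\theta)$. So $U_k\leqslant C(k+1)^\theta$. In all three cases we also have $U_{k+1}+\frac9{10}W_{k+1}\leqslant U_k+C$. Summing over $k$ gives (i).

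(ii) Let $\ell_i$ be the depth of the cusp at level $i\leqslant k$. Let $j\leqslant k$ be the last level at which it is active and $\ell_j^\gamma\leqslant V_j$. If there is none, let $j$ be the first level at which it is active. In both cases $\ell_j^\gamma\leqslant W_j+C$, which concludes if $j=k$.

For $j<i<k$, the cusp is relaxed with strength comparable to $b_0\min(\sigma_i,1/G)$, the largest possible. By \eqref{eq:inner} its gain is more than twice the total loss, and
\[ \sigma_{i+1}\geqslant\min\{(2\Lambda)^\gamma\sigma_i,\ \sigma_i+c\}. \]
Margins are bounded, so the second alternative occurs boundedly often. At the other levels $\ell_i^\gamma/\sigma_i$ does not increase. Hence
\[ \ell^\gamma\leqslant C\ell_{j+1}^\gamma/\sigma_{j+1}=C\ell_{j+1}^\gamma V_{j+1}^{1/\kappa}\leqslant C\ell_j^{\gamma(1+1/\kappa)} . \]
This is $\ell^{\gamma'}\leqslant C\ell_j^\gamma$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:main}}

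Put $h_k=h(x,s_k)$ and $h'_k=h'(\varphi(x),t_k)$. For a large constant $L_0$, define the \emph{excess} $e_k$ to be $\max(h_k,h'_k)$ if this exceeds $L_0\min(h_k,h'_k)$, and $0$ otherwise. It suffices to prove that
\begin{equation}\label{eq:goal}
\sum_{k=k_1}^{k_2}e_k\leqslant C(k_2-k_1)+C(k_2+1)^\theta .
\end{equation}
We consider only levels at most $k_2$. For a cusp $z$, let $i(z)$ be the last level at which it is active, near, and not in a settled couple, when there is such a level. Let $m(z)$ be its depth at level $i(z)$.

\emph{Step 1. If $e_k>0$, and $z$ is the base of the horoball realizing the larger height, then $e_k\leqslant C2^{-|k-i(z)|}m(z)$.}

Let $i\leqslant k$ be the last level at which $z$ is near, and let $\lambda$ be its depth then. If $i<k$, the distance from $z$ to $x$ (or to $\varphi(x)$, for a target cusp) is comparable to the scale at level $i$. The formula for $h_z$ gives $e_k\leqslant C2^{i-k}\lambda$, also when $i=k$. In particular $z$ is active at level $i$, as $L_0$ is large.

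Suppose that $z$ is in a settled couple at level $i$. At each level $l\in[i,k]$, the heights in the two horoballs of the couple are comparable to $\lambda s_l/s_i$ and $\lambda t_l/t_i$. While both are large, \eqref{eq:horo} shows that no other active cusp is near. So no move affects $x$, and $t_l/s_l$ stays constant. The height in the horoball of $z$ is at least $cL_0$ throughout $[i,k]$. By induction on $l$, the two heights therefore stay in bounded ratio up to level $k$. This contradicts $e_k>0$ when $L_0$ is large.

So $i\leqslant i(z)$. If $i<k$, then $i=i(z)$. If $i=k$, then $\lambda\leqslant2^{k-i(z)}m(z)$. The claim follows in both cases.

\emph{Step 2. There are levels $j\leqslant w\leqslant i(z)$ with}
\begin{equation}\label{eq:charge}
m(z)\leqslant C\bigl(1+W_j+e_w^{1/2}\bigr),
\end{equation}
\emph{such that $z$ or its partner is single, active and near at all levels from $j$ to $w$.}

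If $z$ is single at level $i(z)$, take $w=i(z)$ and apply Lemma \ref{lem:budget}(ii). Otherwise let $w$ be the level at which its couple was formed, and let $\ell$ be the larger of the two depths at that level. It is the depth of a single active cusp which is near. By Lemma \ref{lem:partner}, the smaller depth is at least $c/H$, where $H=\max(h_w,h'_w)$. One of these two heights is at most $C\ell$, so $H\leqslant e_w+C\ell$.

Each stretch multiplies the larger depth by some $\Lambda_1$ and the smaller one by some $\Lambda_2\geqslant\Lambda_1^{\beta/2}$. Indeed, up to constant factors independent of $\rho$, the pair $(\Lambda_1,\Lambda_2)$ is $(\rho^{-1},\rho^{-\beta})$ or $(\rho^{-1/\beta},\rho^{-1})$. The initial ratio of the depths is at most $C\ell H$. So the couple settles before the larger depth exceeds $C\ell(\ell H)^\delta$. By \eqref{eq:young},
\[ m(z)\leqslant C(\ell^{\gamma'}+H^{1/2})\leqslant C(\ell^{\gamma'}+e_w^{1/2}), \]
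and Lemma \ref{lem:budget}(ii) gives \eqref{eq:charge}.

\emph{Step 3. Summation.} Let $E=\max_{k\leqslant k_2}e_k$. Steps 1 and 2 and Lemma \ref{lem:budget}(i) give $E\leqslant C(k_2+1)^\theta+CE^{1/2}$. Hence $E$, and every $m(z)$, is at most $C(k_2+1)^\theta$.

By Step 1, the left side of \eqref{eq:goal} is at most $C\sum m(z)$, summed over the cusps that realize an excess in $[k_1,k_2]$. Only boundedly many of them have $j<k_1$ in Step 2. Indeed, if $i(z)\geqslant k_1$, then $z$ or its partner is active and near at level $k_1$. If $i(z)<k_1$, the height in the horoball of $z$ already exceeds $1$ at level $k_1$. For the remaining cusps, $j$ and $w$ lie in $[k_1,k_2]$, and each level is used by boundedly many cusps. So \eqref{eq:charge} and Lemma \ref{lem:budget}(i) yield
\[ \sum_{k=k_1}^{k_2}e_k\leqslant C(k_2-k_1)+C(k_2+1)^\theta+C\sum_{k=k_1}^{k_2}e_k^{1/2}. \]
The last sum is absorbed using $Ce^{1/2}\leqslant e/2+C^2/2$. This proves \eqref{eq:goal}, Proposition \ref{prop:main} and Theorem B. \qed

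\subsection{Comparisons and comments}

Theorem \ref{thm:improve} needs only one small exponent. It therefore also gives a H\"older gap: for $\Delta,\Delta'$ as in Theorem A there is $\alpha<1$ such that every homeomorphism $\partial_\infty\Delta\to\partial_\infty\Delta'$ which is $\alpha$-H\"older together with its inverse, for Bourdon's metrics, is induced by an isomorphism. The light function cannot be dispensed with. The examples of \cite{PalB} are tempered homeomorphisms of the plane that are not quasisymmetric.

In Theorem B the boundary map is quasiconformal and matches cusps, just as in Schwartz's proof. What is lost is uniform control on the diameters of matched horoballs. Our construction lets their ratio grow along geodesics that make few excursions into the horoballs, and restores control only along those that make many. A tangent map at a typical point then need not see the horoballs. We do not know how far the error term can be lowered.

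\begin{ques*}
Let $n\geqslant2$. Are $O(\log)$-sublinearly biLipschitz equivalent nonuniform lattices of $\Hyp^{n+1}$ commensurable up to conjugation?
\end{ques*}

\end{document}
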